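\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Bern}{\mathrm{Bern}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dTV}{d_{\rm TV}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\RCN}{\ensuremath{\mathsf{RCN}}}
\newcommand{\LPN}{\ensuremath{\mathsf{LPN}}}
\newcommand{\PSD}{\ensuremath{\mathsf{PSD}}}

\title{Computational Lower Bounds for Learning Halfspaces\\ with Random Classification Noise}
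\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the number of examples needed to learn a halfspace with margin $\gamma$ to excess error $\eps$ when every label is flipped independently with constant probability. Exhaustive search needs about $\gamma^{-2}\eps^{-1}$ examples, while the best polynomial-time algorithms use about $\gamma^{-2}\eps^{-2}$. Assuming that learning parity with noise in dimension $n$ cannot be solved in time $2^{O(\sqrt n)}$, we show that these algorithms are optimal in both parameters: whenever $\gamma$ is a fixed power of $\eps$, every polynomial-time learner, proper or improper, needs $\gamma^{-2}\eps^{-2+o(1)}$ examples. The same reduction rules out fast rates for learning conjunctions and generalized linear models in polynomial time. A smaller polynomial gap follows from the hardness of planted clique.
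\end{abstract}

\section{Introduction}

Random classification noise, introduced by Angluin and Laird \cite{AL88}, is the simplest model of unreliable labels: each label is flipped independently with the same probability. Halfspaces have long been known to be learnable in polynomial time in this model \cite{Byl94,BFKV98}. Statistically, the noise is almost free. The error of the empirical risk minimizer decays essentially as the inverse of the sample size, as it does without noise \cite{MN06}. The guarantees of known efficient algorithms, however, decay no faster than the inverse square root. This paper asks whether that loss is necessary.

\begin{definition}\label{def:rcn}
Let $0<\eta<\frac12$. In the problem $\RCN(d,\gamma,\eps,m,\eta)$, a random vector $x$ in the unit ball of $\R^d$ and an unknown unit vector $w$ satisfy $|\ip{w}{x}|\ge\gamma$ almost surely. The label $y$ equals $f(x)=\one\{\ip wx>0\}$ with probability $1-\eta$ and $1-f(x)$ with probability $\eta$. A learner \emph{solves} the problem if, for every such $w$ and every such law of $x$, it maps $m$ independent copies of $(x,y)$ to a classifier $\hat f$ that, with probability at least $\frac23$, satisfies
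\[
\Prob\{\hat f(x)\neq y\}\le\eta+\eps .
\]
\end{definition}

The classifier need not be a halfspace. A learner runs in polynomial time if $\hat f$ can be both produced and evaluated in time polynomial in $d$, $1/\gamma$ and $1/\eps$.

For fixed $\eta$, the sample complexity of this problem is $\widetilde\Theta(\gamma^{-2}\eps^{-1})$. Diakonikolas, Diakonikolas, Kane, Wang and Zarifis \cite{DDKWZ23a} gave a polynomial-time learner that uses $\widetilde O(\gamma^{-2}\eps^{-2})$ examples. They also proved a lower bound of $\widetilde\Omega(\gamma^{-1/2}\eps^{-2})$ for efficient statistical query algorithms and low-degree tests. This leaves two questions. Is the quadratic dependence on $1/\eps$ necessary for \emph{all} polynomial-time algorithms? If so, which power of $1/\gamma$ goes with it? We answer both by an average-case reduction from learning parity with noise.

\begin{definition}
In the problem $\LPN(n,\tau)$, a test may request independent samples $(c,b)\in\F_2^n\times\F_2$, with $c$ uniform, and has to decide between
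\begin{align*}
H_0^{\rm L}:&\quad b\sim\Bern(1/2)\text{ independently of }c,\\
H_1^{\rm L}:&\quad b=\ip cs+e,\text{ where } e\sim\Bern(\tau)\text{ independently of }c.
\end{align*}
The secret $s\in\F_2^n$ is uniform and is shared by all samples.
\end{definition}

\begin{hypothesis}\label{hyp:lpn}
There is a constant $0<\tau<\frac12$ such that, for every sequence of randomized tests $\{\psi_n\}$ for $\LPN(n,\tau)$ with running time $2^{O(\sqrt n)}$,
\[
\liminf_{n\to\infty}\ \Prob_{H_0^{\rm L}}\{\psi_n=1\}+\Prob_{H_1^{\rm L}}\{\psi_n=0\}\ge1 .
\]
\end{hypothesis}

The problem \LPN{} has been a basis for cryptography since \cite{BFKL93}, and hardness at the level $2^{\omega(\sqrt n)}$ is assumed, for example, in \cite{YZ16}. For comparison, the algorithm of Blum, Kalai and Wasserman \cite{BKW03} takes time $2^{O(n/\log n)}$. We need the hypothesis for only one value of $\tau$, which may be arbitrarily close to $\frac12$.

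\subsection{Main Results}

We fix $\eta$ and work in the asymptotic regime
\begin{equation}\label{eq:scaling}
\gamma=\eps^{\alpha},\qquad d=\lfloor\gamma^{-2}\rfloor,\qquad m=\lfloor\eps^{-\beta}\rfloor,\qquad \eps\to0,
\end{equation}
where $\alpha>0$ measures the margin and $\beta>0$ the sample size. Lower bounds for this $d$ pass to larger $d$ by padding with zeros. Under Hypothesis~\ref{hyp:lpn}, the $(\alpha,\beta)$ plane splits into the three regions of Fig.~\ref{fig:phase}.

\begin{itemize}
\item \textbf{The Simple Regime: $\beta>2+2\alpha$.} The learner of \cite{DDKWZ23a} succeeds in polynomial time.
\item \textbf{The Hard Regime: $1+2\alpha<\beta<2+2\alpha$.} Minimizing the number of misclassified examples succeeds, but every polynomial-time learner fails.
\item \textbf{The Impossible Regime: $\beta<1+2\alpha$.} Every learner fails, whatever its running time.
\end{itemize}

\begin{figure}[ht]
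\centering
\begin{tikzpicture}[xscale=7,yscale=1.05,font=\small,thick]
\fill[black!20] (0,0)--(1,0)--(1,3)--(0,1)--cycle;
\fill[red!50] (0,1)--(1,3)--(1,4)--(0,2)--cycle;
\fill[green!50] (0,2)--(1,4)--(1,4.4)--(0,4.4)--cycle;
\draw[dashed] (0,2)--(1,2.5) node[right]{$\beta=2+\alpha/2$};
\node[right] at (1,3) {$\beta=1+2\alpha$};
\node[right] at (1,4) {$\beta=2+2\alpha$};
\node at (0.55,0.9) {impossible};
\node at (0.7,2.9) {hard};
\node at (0.25,3.6) {simple};
\draw[->] (0,0)--(1.1,0) node[below]{$\alpha$};
\draw[->] (0,0)--(0,4.8) node[left]{$\beta$};
\node[left] at (0,1) {$1$};
\node[left] at (0,2) {$2$};
\node[below] at (1,0) {$1$};
\node[below left] at (0,0) {$0$};
\end{tikzpicture}
\caption{Phase diagram for learning margin halfspaces with random classification noise. The dashed line is the earlier lower bound for statistical query algorithms and low-degree tests.}
\label{fig:phase}
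\end{figure}

Our contribution is the failure of polynomial-time learners throughout the hard regime (Theorem~\ref{thm:main}). The other statements were known. Thus computational efficiency costs a factor $\eps^{-1+o(1)}$ in the sample size for every $\alpha>0$. The lower bound of \cite{DDKWZ23a} corresponds to the line $\beta=2+\alpha/2$, which drops below the statistical limit once $\alpha>2/3$. Theorem~\ref{thm:main} removes the restriction on the algorithm and also raises this line to meet the upper bound. It holds for every constant noise rate, and even if the learner knows the law of $x$.

The hard instances are conjunctions on at most $\gamma^{-2}$ variables. Hence learning conjunctions or halfspaces on $d$ variables in polynomial time requires $d\,\eps^{-2+o(1)}$ examples (Section~\ref{sec:conj}). There is a similar consequence for generalized linear models (Section~\ref{sec:glm}). In Section~\ref{sec:pc} we obtain part of the hard regime from the planted clique hypothesis instead.

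\subsection{Connections to the Literature}

Our main reduction resembles a scheme that Hajek, Wu and Xu \cite{HWX15} designed for community detection, and our reduction from planted clique adapts their kernel. We first describe that work, and then the other sources.

\paragraph*{Reductions with hidden parents}
To map planted clique to a planted dense subgraph of a large sparse graph, the reduction in \cite{HWX15} gives each new vertex a hidden random parent. It generates the new edges from those of the parents through a Markov kernel that is exact under the null hypothesis. Between children of the same parent the kernel has no signal to pass on, and these edges are drawn from the null distribution. The defect would be visible if the parents were revealed, but a $\chi^2$ computation shows that it disappears after averaging over them.

Our main reduction has three analogous steps. Each example receives a hidden parent, which is now a small binary matrix. Examples whose parent cannot be served by \LPN{} samples receive a null label. Averaging over the parents then hides the defect. In our setting the last step is what produces the exponent $2$: a fraction of about $\eps$ of the parents are defective, yet about $\eps^{-2}$ examples are needed to notice.

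\paragraph*{Hardness of learning with noise}
Statistical query lower bounds \cite{Kea98} do not in general extend to all noise-tolerant algorithms \cite{BKW03}, which is one reason to look for a reduction. Reductions are known for harsher kinds of noise, where the conclusion is that no polynomial number of examples helps; see \cite{KKMS08} for agnostic noise and \cite{DKMR22} for competing with the best halfspace under Massart noise. No such conclusion is possible for Definition~\ref{def:rcn}, since a reduction must stop working at $\gamma^{-2}\eps^{-2}$ examples. Polynomial gaps in sample complexity have been proved by reduction for specially built concept classes \cite{DGR99}, for sparse principal components \cite{BR13}, and for agnostic learning of halfspaces over $3$-sparse vectors \cite{DLS13}. We are not aware of an earlier one for halfspaces or conjunctions with random classification noise.

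\paragraph*{Ingredients of the reduction}
Writing a conjunction as an average of parities is standard, and Fourier expansions of this kind underlie the connections between noisy parity and agnostic learning in \cite{KKMS08,FGKP09}. Rewriting a dense \LPN{} sample as a sparse equation in an encoded secret is an idea used in \cite{YZWGL19,BBTV25}. We encode with a Reed--Solomon code so that the rewriting works for nearly all supports. Encoding hyperedges as sparse examples follows \cite{DLS13,DV21}. The factor $\gamma^{-2}$ comes from hiding the input among many simulated instances, a familiar device that is used for planted coloring in \cite{KVWX23}.

\subsection{Notations}

Write $[n]=\{1,\dots,n\}$ and $a\wedge b=\min\{a,b\}$. The incidence vector of a set $S$ is $\one_S$, and the Hamming weight of a binary vector $v$ is $|v|$. Arithmetic on binary vectors is over $\F_2$. We denote total variation distance by $\dTV$ and the binary entropy function, in bits, by $\Ent$. Other logarithms are natural unless a base is shown, and $\widetilde O$, $\widetilde\Omega$, $\widetilde\Theta$ hide logarithmic factors. Throughout, $\lambda=1-2\eta$, so that every classifier satisfies
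\begin{equation}\label{eq:excess}
\Prob\{\hat f(x)\ne y\}=\eta+\lambda\,\Prob\{\hat f(x)\ne f(x)\}.
\end{equation}
Algorithms may toss biased coins. Rounding the biases to $O(\log(1/\eps))$ bits changes the output law of each reduction below by $o(1)$ in total variation.

\section{Statistical Limits}\label{sec:stat}

This section records the known facts that locate the two boundaries in Fig.~\ref{fig:phase}. None of them is used in the proofs of the computational lower bounds.

\subsection{Lower Bound}

The following is a version of the classical bound of \cite{EHKV89}. Its short proof is in Section~\ref{pf:lower}.

\begin{proposition}\label{prop:lower}
Let $d=\lfloor\gamma^{-2}\rfloor\ge2$ and $\eps\le\lambda/8$. If $m\le\lambda(d-1)/(160\eps)$, then no learner solves $\RCN(d,\gamma,\eps,m,\eta)$.
\end{proposition}

\subsection{Upper Bound}

\begin{proposition}[\cite{MN06,DDKWZ23a}]\label{prop:upper}
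Fix $0<\eta<\frac12$. For every $d$, the problem $\RCN(d,\gamma,\eps,m,\eta)$ can be solved
\begin{enumerate}
\item[(i)] with $m=\widetilde O(\gamma^{-2}\eps^{-1})$, if the running time is unrestricted;
\item[(ii)] with $m=\widetilde O(\gamma^{-2}\eps^{-2})$, in polynomial time.
\end{enumerate}
\end{proposition}

Part (ii) remains true when the flip probability may depend on $x$ and is only bounded by $\eta$, with the same target error $\eta+\eps$ \cite{CKST24,DZ24}. Our lower bound applies to this larger model as well, so those algorithms are also optimal.

In the regime \eqref{eq:scaling}, Propositions~\ref{prop:lower} and~\ref{prop:upper}(i) place the statistical limit at $\beta^*(\alpha)=1+2\alpha$. Proposition~\ref{prop:upper}(ii) shows that polynomial time suffices above $\beta^\sharp(\alpha)=2+2\alpha$. The next section treats the strip between the two lines.

\section{Computational Lower Bounds}\label{sec:comp}

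The argument passes through a detection problem. Proposition~\ref{prop:reduction} reduces \LPN{} to detection, and Proposition~\ref{prop:test} reduces detection to learning. Theorem~\ref{thm:main} combines them.

\begin{definition}\label{def:psd}
A \emph{planted set model} with parameters $(\ell,k,\rho)$ consists of a finite set $V$, a distribution $\mu$ on the $\ell$-subsets of $V$, and a distribution $\Pi$ on the $k$-subsets of $V$, such that $\mu\{x:x\subseteq S\}=\rho$ for every $S$ in the support of $\Pi$. In the planted set detection problem $\PSD(M)$ we observe $M$ pairs $(x,y)$. The sets $x$ are drawn independently from $\mu$, and the labels are conditionally independent with
\begin{align*}
H_0:&\quad y\sim\Bern(\eta),\\
H_1:&\quad y\sim\Bern\big(\eta+\lambda\one\{x\subseteq S\}\big),\text{ for a single hidden }S\sim\Pi .
\end{align*}
We write $\Prob_0$ and $\Prob_1$ for the two laws of the observations.
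\end{definition}

Under $H_1$, the sets with label $1$ form a random hypergraph whose edge density inside $S$ is $(1-\eta)/\eta$ times its density elsewhere. This is a hypergraph analogue of the planted dense subgraph model of \cite{HWX15}. Counting the edges detects $S$ once $M\gg\rho^{-2}$. We construct a model in which, under Hypothesis~\ref{hyp:lpn}, no efficient test does substantially better.

Let $\ell,h,r$ be positive integers with $2^h\ge\ell$, and put $n=rh$. Fix an $\F_2$-linear identification of $\F_2^h$ with the field $\F_{2^h}$, and view $s\in\F_2^n$ as a polynomial of degree less than $r$ over this field. Evaluation at $\ell$ distinct points defines matrices $G_1,\dots,G_\ell\in\F_2^{h\times n}$. Counting roots gives
\begin{equation}\label{eq:rs}
s\neq0\quad\Longrightarrow\quad|\{j\in[\ell]:G_js=0\}|<r .
\end{equation}
Let $V=[\ell]\times\F_2^h\times\F_2$. For $a=(a_1,\dots,a_\ell)\in(\F_2^h)^\ell$, $z\in\F_2^\ell$ and $s\in\F_2^n$, define
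\begin{equation}\label{eq:model}
x(a,z)=\{(j,a_j,z_j):j\in[\ell]\},\qquad
S_s=\{(j,u,\ip{u}{G_js}):j\in[\ell],\ u\in\F_2^h\}.
\end{equation}
Let $\mu$ and $\Pi$ be the laws of $x(a,z)$ and $S_s$ for uniform $a$, $z$ and $s$. We have $x(a,z)\subseteq S_s$ exactly when $z_j=\ip{a_j}{G_js}$ for all $j$. Hence \eqref{eq:model} is a planted set model with $k=\ell2^h$ and $\rho=2^{-\ell}$.

Each label will be computed from $t$ noisy bits, where
\[
t=\left\lceil\frac{8}{(1-2\tau)^2}\log\frac1{\eta\wedge\frac14}\right\rceil .
\]
Let $B=\{g\in\F_2^t:|g|\le(1+2\tau)t/4\}$, and let $p_0$ and $p_1$ be the probabilities of $B$ under $\Bern(1/2)^{\otimes t}$ and $\Bern(\tau)^{\otimes t}$. Set
\begin{equation}\label{eq:kernel}
\phi(g)=\eta+\lambda\,\frac{\one\{g\in B\}-p_0}{p_1-p_0}.
\end{equation}
Lemma~\ref{lmm:kernel} shows that $\phi$ takes values in $[0,1]$. The kernel $g\mapsto\Bern(\phi(g))$ then maps $\Bern(1/2)^{\otimes t}$ to $\Bern(\eta)$ and $\Bern(\tau)^{\otimes t}$ to $\Bern(1-\eta)$.

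A \emph{parent} is a matrix $P\in\F_2^{t\times\ell}$. It determines the linear map
\[
\Lambda_P:(\F_2^h)^\ell\to(\F_2^n)^t,\qquad
\Lambda_P(a)=\Big(\sum_{j=1}^\ell P_{ij}\,G_j^\top a_j\Big)_{i\in[t]} .
\]
Call $P$ \emph{good} if $\Lambda_P$ is onto, and \emph{bad} otherwise. The reduction produces each of the $M$ examples by the following steps, using fresh randomness each time.
\begin{enumerate}
\item Draw a parent $P$ and a vector $z\in\F_2^\ell$, independently and uniformly.
\item If $P$ is good, request $t$ new samples $(c_1,b_1),\dots,(c_t,b_t)$. Draw $a$ uniformly from the solutions of $\Lambda_P(a)=(c_1,\dots,c_t)$, and put $g=(b_1,\dots,b_t)+Pz$.
\item If $P$ is bad, draw $a\in(\F_2^h)^\ell$ and $g\in\F_2^t$ independently and uniformly.
\item Output $x(a,z)$ with a label $y\sim\Bern(\phi(g))$, and discard $P$.
\end{enumerate}
By Gaussian elimination, each example takes time polynomial in $\ell$, $n$ and $t$.

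To see why this works, let $\Delta\in\F_2^\ell$ mark the elements of $x(a,z)$ that lie outside $S_s$. Under $H_1^{\rm L}$, a good parent yields $g=P\Delta+e$, where $e$ is the vector of \LPN{} errors. If $x\subseteq S_s$, then $g=e$. Otherwise, for a uniform $P$, the vector $P\Delta$ is uniform. So the labels would have exactly the required law if every parent were good. A fraction $q$ of the parents are bad, and $q$ will be only slightly larger than $\rho$. A coupling argument would charge an error of $Mq$, which would confine us to $M\ll1/\rho$, where there is nothing to learn. However, the parent is hidden. After averaging over it, the conditional probability of each label is off by $O(q)$, and the cost in $\chi^2$-divergence is only $O(q^2)$ per example. This gives the following proposition, proved in Section~\ref{pf:reduction}.

\begin{proposition}\label{prop:reduction}
Let $0<\sigma\le\frac12$, and assume that $2^h\ge\ell$ and $2^tr\le\sigma\ell$. Let $\mathbb Q_0$ and $\mathbb Q_1$ be the laws of the $M$ output examples under $H_0^{\rm L}$ and $H_1^{\rm L}$. Then, for the model \eqref{eq:model}, $\mathbb Q_0=\Prob_0$ and
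\begin{equation}\label{eq:tv}
\dTV(\mathbb Q_1,\Prob_1)\le 2^{t+1}\lambda\,\rho^{1-\Ent(\sigma)}\sqrt{M/\eta}.
\end{equation}
\end{proposition}

Next we turn a learner into a test. The rule $x\subseteq S$ is a halfspace in the incidence vector of $x$, with margin of order $k^{-1/2}$ up to factors of $\ell$. A learner that handles margin $\gamma$ can therefore learn about $\gamma^{-2}/k$ independent copies of the model at once, and it has to share its examples among them. We place the input in a random copy and simulate the others. The proof is in Section~\ref{pf:test}.

\begin{proposition}\label{prop:test}
Consider a planted set model on $V$ with parameters $(\ell,k,\rho)$, and let $T$ be a positive integer such that
\begin{equation}\label{eq:cond}
4(\ell+1)^2(Tk+\ell^2)\le\gamma^{-2},\qquad T|V|+1\le d,\qquad \eps\le\lambda\rho/16 .
\end{equation}
If a learner solves $\RCN(d,\gamma,\eps,m,\eta)$, then $\PSD(M)$ has a test with Type-I+II error probability at most $\frac23$, where
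\begin{equation}\label{eq:M}
M=\left\lceil\frac{10m}{T}\right\rceil+\left\lceil\frac{400}{\lambda^2\rho}\right\rceil .
\end{equation}
The test runs the learner once and evaluates its output at most $M$ times. It draws at most $T$ times from $\Pi$ and $m$ times from $\mu$, and otherwise takes time polynomial in $d$, $m$ and $M$.
\end{proposition}

Choosing the parameters, as is done in Section~\ref{pf:main}, gives the main result.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:lpn}. Fix $0<\eta<\frac12$, $\alpha>0$ and
\[
0<\beta<\beta^\sharp(\alpha)=2+2\alpha .
\]
Let $\gamma$, $d$ and $m$ be given by \eqref{eq:scaling}. Then there is no sequence $\eps\to0$ along which a randomized polynomial-time learner solves $\RCN(d,\gamma,\eps,m,\eta)$.
\end{theorem}

\begin{remark}\label{rmk:noise}
The noise rate may also approach $\frac12$. The proof is written so that it covers any $\eta=\eta(\eps)$ with $\eta\ge\eta_0$ and $1-2\eta\ge\eps^{1-c_0}$, where $\eta_0$ and $c_0$ are positive constants.
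\end{remark}

\section{Extensions and Open Problems}

We give three further results, on conjunctions, on generalized linear models, and on hardness based on planted clique. We then list the questions that remain.

\subsection{Conjunctions and Halfspaces without a Margin}\label{sec:conj}

When the complexity of the class is measured by the number of variables $d$, both conjunctions and halfspaces can be learned from $\widetilde O(d/\eps)$ noisy examples \cite{Lai88,MN06}. In the next statement, learning is meant as in Definition~\ref{def:rcn}, with the concept class changed.

\begin{corollary}\label{cor:conj}
Assume Hypothesis~\ref{hyp:lpn}. Fix $0<\eta<\frac12$, $\alpha>0$ and $0<\delta<1$, and let $d=\lfloor\eps^{-2\alpha}\rfloor$. No polynomial-time algorithm learns conjunctions on $\{0,1\}^d$, or halfspaces in $\R^d$, to error $\eta+\eps$ from $d\,\eps^{-2+\delta}$ examples.
\end{corollary}

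\begin{proof}
Take $\beta=2+2\alpha-\delta$. For halfspaces the claim is immediate from Theorem~\ref{thm:main}. The proof of that theorem runs the learner only on encodings of subsets $x$ of a ground set with fewer than $d$ elements, labeled by a rule $x\subseteq S$. Encode $x$ by its incidence vector instead. The rule is then the conjunction of the negations of the variables outside $S$, and the rest of the proof is unchanged.
\end{proof}

\subsection{Generalized Linear Models}\label{sec:glm}

Suppose that $\|x\|\le1$, $y\in\{0,1\}$ and $\E[y\mid x]=u(\ip wx)$, where $\|w\|\le W$ and $u$ is a known nondecreasing $1$-Lipschitz function. The GLMtron algorithm \cite{KKKS11} estimates the regression function in polynomial time with mean squared error $\widetilde O(W/\sqrt m)$. In dimension $d\le W^2$, least squares over a net achieves the faster rate $\widetilde O(W^2/m)$. The next corollary shows that this rate is out of reach in polynomial time.

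\begin{corollary}\label{cor:glm}
Assume Hypothesis~\ref{hyp:lpn}. Fix $\alpha>0$ and $0<\delta<1$. Let $W=\eps^{-\alpha}$, $d=\lfloor W^2\rfloor$ and $u(v)=\frac12+\frac14\max\{-1,v\wedge1\}$. No polynomial-time estimator $\hat g$ based on $W^2\eps^{-2+\delta}$ examples guarantees
$\E_x(\hat g(x)-u(\ip wx))^2\le\eps/8$ with probability at least $\frac23$.
\end{corollary}

\begin{proof}
Take an instance of Definition~\ref{def:rcn} with $\eta=\frac14$ and $\gamma=1/W$, and multiply its weight vector by $W$. This is a generalized linear model with link $u$, whose regression function takes only the values $\frac14$ and $\frac34$. Put $\hat f=\one\{\hat g>\frac12\}$. Wherever $\hat f\ne f$, the squared error of $\hat g$ is at least $\frac1{16}$. Thus $\Prob\{\hat f\neq f\}\le2\eps$, and by \eqref{eq:excess} the error of $\hat f$ is at most $\eta+\eps$. This contradicts Theorem~\ref{thm:main}.
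\end{proof}

\subsection{Lower Bounds from Planted Clique}\label{sec:pc}

Let $\mathcal G(N,\theta)$ be the Erd\H{o}s--R\'enyi graph with edge probability $\theta$, and let $\mathcal G(N,k,\theta)$ be the same graph with a clique added on a uniformly random set of $k$ vertices. The following is the assumption used in \cite{HWX15}.

\begin{hypothesis}\label{hyp:pc}
Let $0<\theta\le\frac12$ be a constant. Whenever $\limsup\log k/\log N<\frac12$, the Type-I+II error probability of any sequence of randomized polynomial-time tests between $\mathcal G(N,\theta)$ and $\mathcal G(N,k,\theta)$ has limit inferior at least $1$.
\end{hypothesis}

Here the parent of an example is a pair of vertices, and the truncated kernel of \cite{HWX15} applies with little change. The proof is in Section~\ref{pf:pc}.

\begin{theorem}\label{thm:pc}
Fix $0<\eta<\frac12$ and $\alpha>0$. Assume Hypothesis~\ref{hyp:pc} for a value of $\theta$ such that
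$m_0=\lfloor\log\frac1\theta\big/\log\frac{1-\eta}{\eta}\rfloor\ge2$, and let
\[
0<\beta<1+2\alpha+\frac{m_0-1}{m_0+1}\Big(2\alpha\wedge\frac12\Big).
\]
Let $\gamma=\eps^\alpha$, $m=\lfloor\eps^{-\beta}\rfloor$ and $d=\lfloor\gamma^{-2}\eps^{-1}\rfloor$. Then there is no sequence $\eps\to0$ along which a randomized polynomial-time learner solves $\RCN(d,\gamma,\eps,m,\eta)$.
\end{theorem}

The usual case $\theta=\frac12$ thus gives a polynomial gap for every $\alpha>0$ and every $\eta\ge\sqrt2-1$. If Hypothesis~\ref{hyp:pc} holds for all $\theta$, then for every $\eta$ and every $\alpha\ge\frac14$, efficient learning requires $\gamma^{-2}\eps^{-3/2+o(1)}$ examples.

\subsection{Open Problems}

Theorem~\ref{thm:pc} does not reach the exponent $2$, and we do not know whether planted clique in graphs implies the full hard regime. Theorem~\ref{thm:main} determines exponents only. It says nothing about logarithmic factors, about margins $\gamma=\eps^{o(1)}$, or about noise rates that tend to zero. Finally, our examples follow a specially designed distribution. For Gaussian examples a related gap is known for statistical query algorithms \cite{DDKWZ23b}, and our reduction does not address it.

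\begin{thebibliography}{99}
\small
\bibitem{AL88} D. Angluin and P. Laird. Learning from noisy examples. \emph{Machine Learning}, 2(4), 1988.
\bibitem{BBTV25} K. Bangachev, G. Bresler, S. Tiegel, and V. Vaikuntanathan. Near-optimal time-sparsity trade-offs for solving noisy linear equations. In \emph{STOC}, 2025.
\bibitem{BR13} Q. Berthet and P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. In \emph{COLT}, 2013.
\bibitem{BFKV98} A. Blum, A. Frieze, R. Kannan, and S. Vempala. A polynomial-time algorithm for learning noisy linear threshold functions. \emph{Algorithmica}, 22, 1998.
\bibitem{BFKL93} A. Blum, M. Furst, M. Kearns, and R. Lipton. Cryptographic primitives based on hard learning problems. In \emph{CRYPTO}, 1993.
\bibitem{BKW03} A. Blum, A. Kalai, and H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. \emph{J. ACM}, 50(4), 2003.
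\bibitem{Byl94} T. Bylander. Learning linear threshold functions in the presence of classification noise. In \emph{COLT}, 1994.
\bibitem{CKST24} G. Chandrasekaran, V. Kontonis, K. Stavropoulos, and K. Tian. Learning noisy halfspaces with a margin: Massart is no harder than random. In \emph{NeurIPS}, 2024.
\bibitem{DLS13} A. Daniely, N. Linial, and S. Shalev-Shwartz. More data speeds up training time in learning halfspaces over sparse vectors. In \emph{NIPS}, 2013.
\bibitem{DV21} A. Daniely and G. Vardi. From local pseudorandom generators to hardness of learning. In \emph{COLT}, 2021.
\bibitem{DGR99} S. Decatur, O. Goldreich, and D. Ron. Computational sample complexity. \emph{SIAM J. Comput.}, 29(3), 1999.
\bibitem{DDKWZ23a} I. Diakonikolas, J. Diakonikolas, D. Kane, P. Wang, and N. Zarifis. Information-computation tradeoffs for learning margin halfspaces with random classification noise. In \emph{COLT}, 2023.
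\bibitem{DDKWZ23b} I. Diakonikolas, J. Diakonikolas, D. Kane, P. Wang, and N. Zarifis. Near-optimal bounds for learning Gaussian halfspaces with random classification noise. In \emph{NeurIPS}, 2023.
\bibitem{DKMR22} I. Diakonikolas, D. Kane, P. Manurangsi, and L. Ren. Cryptographic hardness of learning halfspaces with Massart noise. In \emph{NeurIPS}, 2022.
\bibitem{DZ24} I. Diakonikolas and N. Zarifis. A near-optimal algorithm for learning margin halfspaces with Massart noise. In \emph{NeurIPS}, 2024.
\bibitem{EHKV89} A. Ehrenfeucht, D. Haussler, M. Kearns, and L. Valiant. A general lower bound on the number of examples needed for learning. \emph{Information and Computation}, 82(3), 1989.
\bibitem{FGKP09} V. Feldman, P. Gopalan, S. Khot, and A. Ponnuswami. On agnostic learning of parities, monomials, and halfspaces. \emph{SIAM J. Comput.}, 39(2), 2009.
\bibitem{HWX15} B. Hajek, Y. Wu, and J. Xu. Computational lower bounds for community detection on random graphs. In \emph{COLT}, 2015.
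\bibitem{KKKS11} S. Kakade, A. Kalai, V. Kanade, and O. Shamir. Efficient learning of generalized linear and single index models with isotonic regression. In \emph{NIPS}, 2011.
\bibitem{KKMS08} A. Kalai, A. Klivans, Y. Mansour, and R. Servedio. Agnostically learning halfspaces. \emph{SIAM J. Comput.}, 37(6), 2008.
\bibitem{Kea98} M. Kearns. Efficient noise-tolerant learning from statistical queries. \emph{J. ACM}, 45(6), 1998.
\bibitem{KVWX23} P. Kothari, S. Vempala, A. Wein, and J. Xu. Is planted coloring easier than planted clique? In \emph{COLT}, 2023.
\bibitem{Lai88} P. Laird. \emph{Learning from Good and Bad Data}. Kluwer, 1988.
\bibitem{MN06} P. Massart and \'E. N\'ed\'elec. Risk bounds for statistical learning. \emph{Ann. Statist.}, 34(5), 2006.
\bibitem{YZ16} Y. Yu and J. Zhang. Cryptography with auxiliary input and trapdoor from constant-noise LPN. In \emph{CRYPTO}, 2016.
\bibitem{YZWGL19} Y. Yu, J. Zhang, J. Weng, C. Guo, and X. Li. Collision resistant hashing from sub-exponential learning parity with noise. In \emph{ASIACRYPT}, 2019.
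\end{thebibliography}

\appendix

\section{Proofs}

\subsection{Proof of Proposition~\ref{prop:lower}}\label{pf:lower}

\begin{proof}
Let $p=8\eps/\lambda\le1$. Let $x$ equal the first standard basis vector with probability $1-p$, and each of the other $d-1$ basis vectors, which we call light, with probability $p/(d-1)$. Draw $w$ uniformly from $\{\pm d^{-1/2}\}^d$. The margin is $d^{-1/2}\ge\gamma$.

The expected number of light examples is $mp\le(d-1)/20$. By Markov's inequality, with probability at least $0.9$, at least half of the light vectors are absent from the sample. Given the sample and $\hat f$, the values of $f$ on the absent vectors are independent fair bits. So with conditional probability at least $\frac12$, the classifier is wrong on at least half of the absent light vectors. In that case $\Prob\{\hat f\ne f\}\ge p/4$, and by \eqref{eq:excess} the error is at least $\eta+2\eps$. The failure probability averaged over $w$ is therefore at least $0.45>\frac13$.
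\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduction}}\label{pf:reduction}

We need two lemmas. The first checks that \eqref{eq:kernel} defines a Markov kernel with the required marginals.

\begin{lemma}\label{lmm:kernel}
The function $\phi$ takes values in $[0,1]$, and $\max\phi-\min\phi\le2\lambda$. Its mean is $\eta$ under $\Bern(1/2)^{\otimes t}$ and $1-\eta$ under $\Bern(\tau)^{\otimes t}$.
\end{lemma}

\begin{proof}
The threshold $(1+2\tau)/4$ is at distance $(1-2\tau)/4$ from both $\tau$ and $\frac12$. By Hoeffding's inequality and the choice of $t$,
\[
\max\{p_0,1-p_1\}\le\exp\big(-t(1-2\tau)^2/8\big)\le\eta\wedge\tfrac14 .
\]
Hence $p_1-p_0\ge\max\{\lambda,\frac12\}$. It follows that
\[
\min\phi=\eta-\frac{\lambda p_0}{p_1-p_0}\ge\eta-p_0\ge0,\qquad
\max\phi=1-\eta+\frac{\lambda(1-p_1)}{p_1-p_0}\le1-\eta+(1-p_1)\le1,
\]
and that $\max\phi-\min\phi=\lambda/(p_1-p_0)\le2\lambda$. By \eqref{eq:kernel}, the two means are $\eta$ and $\eta+\lambda=1-\eta$.
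\end{proof}

The second lemma shows that bad parents are almost as rare as positive examples.

\begin{lemma}\label{lmm:bad}
Under the assumptions of Proposition~\ref{prop:reduction}, a uniform parent is bad with probability
$q\le2^t\,2^{-(1-\Ent(\sigma))\ell}$.
\end{lemma}

\begin{proof}
Let $P$ be bad, with columns $P_1,\dots,P_\ell\in\F_2^t$. The image of $\Lambda_P$ is a proper subspace, so it is orthogonal to some nonzero $(s_1,\dots,s_t)\in(\F_2^n)^t$. For $u\in\F_2^t$ write $s(u)=\sum_iu_is_i$. For every $a$,
\[
0=\sum_{i=1}^t\Big\langle s_i,\sum_{j=1}^\ell P_{ij}G_j^\top a_j\Big\rangle=\sum_{j=1}^\ell\ip{G_j\,s(P_j)}{a_j}.
\]
Therefore $G_j\,s(P_j)=0$ for every $j$.

The set $U=\{u:s(u)=0\}$ is a proper subspace of $\F_2^t$, because some $s_i$ is nonzero. If $u\notin U$, then \eqref{eq:rs} applied to $s(u)$ shows that fewer than $r$ columns of $P$ equal $u$. So fewer than $2^tr\le\sigma\ell$ columns lie outside $U$. Choosing a nonzero $v\in\F_2^t$ orthogonal to $U$, we obtain $|v^\top P|\le\sigma\ell$.

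For each fixed nonzero $v$ and a uniform $P$, the vector $v^\top P$ is uniform on $\F_2^\ell$. At most $2^{\Ent(\sigma)\ell}$ vectors have weight at most $\sigma\ell$. A union bound over $v$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Different examples use different samples and independent coins. They are therefore i.i.d.\ under $H_0^{\rm L}$, and i.i.d.\ given $s$ under $H_1^{\rm L}$. Consider a single example.

If $P$ is good, then $\Lambda_P$ is a surjective linear map, so its fibers all have the same size. Since $(c_1,\dots,c_t)$ is uniform, $a$ is uniform. If $P$ is bad, $a$ is uniform by construction. In both cases $a$ is drawn without reference to $z$. Thus $P$, $a$ and $z$ are independent and uniform, under $H_0^{\rm L}$ and also under $H_1^{\rm L}$ for each fixed $s$. In particular, $x(a,z)\sim\mu$.

Under $H_0^{\rm L}$, the bits $b_1,\dots,b_t$ are uniform and independent of $(P,a,z)$. So $g$ is uniform given $(P,a,z)$, whether $P$ is good or bad. By Lemma~\ref{lmm:kernel}, $y\sim\Bern(\eta)$ independently of $x$. This proves $\mathbb Q_0=\Prob_0$.

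Now assume $H_1^{\rm L}$ and fix $s$. Put $\Delta_j=z_j+\ip{a_j}{G_js}$, so that $x(a,z)\subseteq S_s$ if and only if $\Delta=0$. For a good parent,
\[
g_i=\ip{c_i}{s}+e_i+(Pz)_i=\sum_{j=1}^\ell P_{ij}\big(\ip{a_j}{G_js}+z_j\big)+e_i=(P\Delta)_i+e_i ,
\]
where $e\sim\Bern(\tau)^{\otimes t}$ is independent of $(P,a,z)$. The set $x=x(a,z)$ determines $(a,z)$, and $P$ is independent of it. Hence the conditional probability of $y=1$ given $x$ is
\[
\widetilde\pi(x)=\E_{P,e}\big[\one\{P\text{ good}\}\,\phi(P\Delta+e)+\one\{P\text{ bad}\}\,\eta\big].
\]
Compare this with $\pi(x)=\E_{P,e}[\phi(P\Delta+e)]$, in which $P$ ranges over all parents. If $\Delta=0$, then $P\Delta+e=e$. If $\Delta\ne0$, then $P\Delta$ is uniform on $\F_2^t$, and so is $P\Delta+e$. By Lemma~\ref{lmm:kernel},
\[
\pi(x)=\eta+\lambda\one\{x\subseteq S_s\},
\]
which is the label probability required by $H_1$. Since $\eta$ is an average of values of $\phi$, the same lemma gives $|\widetilde\pi(x)-\pi(x)|\le2\lambda q$ for every $x$.

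The actual and the required law of one example have the same $x$-marginal. The $\chi^2$-divergence of the first from the second is thus
\[
\E_{x\sim\mu}\,\frac{(\widetilde\pi(x)-\pi(x))^2}{\pi(x)(1-\pi(x))}\le\frac{4\lambda^2q^2}{\eta(1-\eta)}\le\frac{8\lambda^2q^2}{\eta}.
\]
The Kullback--Leibler divergence is at most the $\chi^2$-divergence, and it is additive over independent examples. By Pinsker's inequality, the two laws of $M$ examples given $s$ are within total variation distance $2\lambda q\sqrt{M/\eta}$. Averaging over $s$ does not increase this bound, and Lemma~\ref{lmm:bad} yields \eqref{eq:tv}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:test}}\label{pf:test}

\begin{proof}
We first define the distributions on which the learner is run. For $i\in[T]$ and an $\ell$-subset $x$ of $V$, let
\[
\Psi(i,x)=\frac1{\ell+1}\big(\one_{\{i\}\times x},\,1\big)\in\R^{[T]\times V}\times\R ,
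\]
padded with zeros to dimension $d$. This vector lies in the unit ball. Given $k$-subsets $S_1,\dots,S_T$ of $V$, let $S^\cup=\bigcup_i\{i\}\times S_i$ and $\bar w=(\one_{S^\cup},\frac12-\ell)$, padded in the same way. Then
\[
(\ell+1)\ip{\bar w}{\Psi(i,x)}=|x\cap S_i|-\ell+\tfrac12 ,
\]
which equals $\frac12$ if $x\subseteq S_i$ and is at most $-\frac12$ otherwise. Moreover $\|\bar w\|^2\le Tk+\ell^2$. By \eqref{eq:cond}, the unit vector $\bar w/\|\bar w\|$ has margin at least $\gamma$. Let $\mathcal D(S_1,\dots,S_T)$ be the law of $(\Psi(i,x),y)$ when $i$ is uniform, $x\sim\mu$ and $y\sim\Bern(\eta+\lambda\one\{x\subseteq S_i\})$. We have shown that it is an instance of Definition~\ref{def:rcn}.

Let $M_1$ and $M_2$ be the two terms in \eqref{eq:M}. The test proceeds as follows.
\begin{enumerate}
\item Draw $I$ uniformly from $[T]$, and draw $S_i\sim\Pi$ independently for $i\ne I$.
\item Generate $m$ training examples. For each one, draw $i$ uniformly from $[T]$. If $i\ne I$, simulate $(x,y)$ using $S_i$. If $i=I$, take the next unused pair $(x,y)$ among the first $M_1$ observations; if none is left, stop and declare $H_0$. The training example is $(\Psi(i,x),y)$.
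\item Run the learner to obtain $\hat f$, and let $R=\{x:\hat f(\Psi(I,x))=1\}$. The learner and the evaluations of $\hat f$ are cut off at their time bounds, with default value $0$.
\item Compute $Z=\sum\one\{x\in R\}(2y-1)$ over the last $M_2$ observations. Declare $H_1$ if $Z\ge\lambda\rho M_2/2$, and $H_0$ otherwise.
\end{enumerate}

Under $H_0$,\[
\E[Z\mid R]=-\lambda\mu(R)M_2,\qquad \mathrm{Var}(Z\mid R)\le\mu(R)M_2,
\]
because the last $M_2$ observations are independent of $R$. If $\mu(R)=0$, then $Z=0$ and the test declares $H_0$. Otherwise, Chebyshev's inequality and the bound $(\mu(R)+\rho/2)^2\ge2\mu(R)\rho$ show that the Type-I error probability given $R$ is at most
\[
\frac{\mu(R)}{\lambda^2M_2(\mu(R)+\rho/2)^2}\le\frac1{2\lambda^2\rho M_2}\le\frac1{800}.
\]

Under $H_1$, write $S_I$ for the hidden set of the input. Consider a variant of the test in which Step~2 has an unlimited supply of observations. The number of training examples with $i=I$ has mean $m/T$. By Markov's inequality, the variant and the actual test can be coupled so that they differ with probability at most $\frac1{10}$.

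In the variant, conditionally on any value of $I$, the sets $S_1,\dots,S_T$ are i.i.d.\ with law $\Pi$, and the training examples are i.i.d.\ from $\mathcal D(S_1,\dots,S_T)$. So $I$ is independent of $(S_1,\dots,S_T,\hat f)$. Let
\[
\xi_i=\mu\big\{x:\hat f(\Psi(i,x))\ne\one\{x\subseteq S_i\}\big\}.
\]
With probability at least $\frac23$ the learner succeeds, and then \eqref{eq:excess} and \eqref{eq:cond} give $\frac1T\sum_i\xi_i\le\eps/\lambda\le\rho/16$. On this event at least three quarters of the indices satisfy $\xi_i\le\rho/4$. Hence $\xi_I\le\rho/4$ with probability at least $\frac12$.

Condition on $I$, $S_I$ and $R$ with $\xi_I\le\rho/4$, and let $F=\{x:x\subseteq S_I\}$. Then $\mu(F)=\rho$ and $\mu(R\triangle F)=\xi_I$. The mean and variance of $Z$ satisfy
\[
\E Z=\lambda M_2\big(\mu(R\cap F)-\mu(R\setminus F)\big)=\lambda M_2(\rho-\xi_I)\ge\tfrac34\lambda\rho M_2,
\qquad \mathrm{Var}\,Z\le\tfrac54\rho M_2 .
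\]
By Chebyshev's inequality, the variant declares $H_0$ with conditional probability at most $20/(\lambda^2\rho M_2)\le\frac1{20}$. Altogether, the Type-I+II error probability of the test is at most
$\frac1{800}+\frac1{10}+\frac12+\frac1{20}<\frac23$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{pf:main}

\begin{proof}
We allow $\eta$ to vary as in Remark~\ref{rmk:noise}. Then $t$ and $1/\eta$ are bounded. Suppose that a polynomial-time learner solves the problem along a sequence $\eps\to0$. Choose a constant $\delta$ such that
\[
0<\delta<\alpha\wedge\tfrac14,\qquad \beta<2+2\alpha-4\delta ,
\]
and let $\sigma\in(0,\frac12)$ satisfy $\Ent(\sigma)=\delta$. Define
\begin{equation}\label{eq:params}
\ell=\Big\lfloor\log_2\frac{\lambda}{16\eps}\Big\rfloor,\qquad h=\lceil\delta\ell\rceil,\qquad r=\lfloor\sigma2^{-t}\ell\rfloor,\qquad
T=\Big\lfloor\frac{\gamma^{-2}}{8(\ell+1)^2k}\Big\rfloor ,
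\end{equation}
where $k=\ell2^h$ and $\rho=2^{-\ell}$ as in \eqref{eq:model}. Each of $\ell$, $h$ and $r$ is $\Theta(\log(1/\eps))$, so $n=rh=\Theta(\log^2(1/\eps))$. We also have
\[
16\eps\le\lambda\rho\le32\eps,\qquad k\le2\ell\,\eps^{-\delta},\qquad T\ge\eps^{-2\alpha+\delta+o(1)}\to\infty .
\]

For small $\eps$ we have $2^h\ge\ell$, and $2^tr\le\sigma\ell$ holds by \eqref{eq:params}. So Proposition~\ref{prop:reduction} applies. Since $\ell^2\le k\le Tk$, the choice of $T$ gives the first condition in \eqref{eq:cond}. The second holds because $T|V|+1=2Tk+1\le d$, and the third was noted above. Proposition~\ref{prop:test} therefore provides a test for $\PSD(M)$ with Type-I+II error probability at most $\frac23$.

By the choice of $\delta$, we have $m/T\le\eps^{-2+3\delta}$ for small $\eps$. Hence $M=O(\eps^{-2+3\delta}+\lambda^{-2}\rho^{-1})$. Using $\lambda\rho\le32\eps$ and $\rho\ge\eps$ in \eqref{eq:tv}, we obtain
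\[
\dTV(\mathbb Q_1,\Prob_1)^2=O\big(\lambda^2\rho^{2-2\delta}M\big)
=O\big(\eps^{2-2\delta}\eps^{-2+3\delta}+\rho^{1-2\delta}\big)
=O\big(\eps^\delta+\rho^{1-2\delta}\big)\to0 .
\]
Applying the test to the output of the reduction thus gives a test for $\LPN(n,\tau)$ with Type-I+II error probability at most $\frac23+o(1)$. The field $\F_{2^h}$ can be constructed in time $2^{O(h)}$, and $\mu$ and $\Pi$ can be sampled in time polynomial in $k$. The total running time is therefore $\eps^{-O(1)}=2^{O(\sqrt n)}$. As $n\to\infty$ along the sequence, this contradicts Hypothesis~\ref{hyp:lpn}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pc}}\label{pf:pc}

\begin{proof}
Consider the planted set model in which $V=[N]$, $\ell=2$, and both $\mu$ and $\Pi$ are uniform. Here $\rho=\binom k2/\binom N2$. We map a graph $G$ on $[N]$ to an instance of $\PSD(M)$.

Draw $M$ pairs independently from $\mu$, and call each draw a child of the pair it equals. Let $P_j=\Bern(1-\eta)^{\otimes j}$ and $Q_j=\Bern(\eta)^{\otimes j}$. Independently for each pair, with $j$ its number of children, draw the vector of their labels from
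\[
\begin{cases}
P_j & \text{if } j\le m_0 \text{ and the pair is an edge of } G,\\
(Q_j-\theta P_j)/(1-\theta) & \text{if } j\le m_0 \text{ and the pair is not an edge of } G,\\
Q_j & \text{if } j>m_0 .
\end{cases}
\]
The second line is a probability distribution, because $P_j\le(\frac{1-\eta}{\eta})^jQ_j\le Q_j/\theta$ pointwise when $j\le m_0$.

A pair that is an edge with probability $\theta$ receives labels with law exactly $Q_j$. So $\mathcal G(N,\theta)$ is mapped to $\Prob_0$. Under $\mathcal G(N,k,\theta)$, the labels have the law required by $H_1$, with $S$ equal to the clique, unless some pair inside the clique has more than $m_0$ children. By a union bound, the output is within total variation distance
\begin{equation}\label{eq:tvpc}
\binom k2\bigg(M\Big/\binom N2\bigg)^{m_0+1}=\binom k2^{-m_0}(M\rho)^{m_0+1}
\end{equation}
of $\Prob_1$.

Now suppose that a polynomial-time learner succeeds along a sequence $\eps\to0$. Choose $0<\kappa<2\alpha\wedge\frac12$ such that $\beta<1+2\alpha+\frac{m_0-1}{m_0+1}\kappa$. Let $k=\lceil\eps^{-\kappa}\rceil$, let $N$ be the largest integer for which $\rho\ge16\eps/\lambda$, and let $T=\lfloor\gamma^{-2}/(72k)\rfloor$. Then
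\[
\rho=\Theta(\eps),\qquad N=\Theta(\eps^{-\kappa-1/2}),\qquad T=\Theta(\eps^{\kappa-2\alpha}),\qquad
\frac{\log k}{\log N}\to\frac{\kappa}{\kappa+1/2}<\frac12 .
\]
For small $\eps$ we have $36(Tk+4)\le72Tk\le\gamma^{-2}$, and $TN+1=O(\gamma^{-2}\eps^{-1/2})$ is at most $d$. So \eqref{eq:cond} holds, and Proposition~\ref{prop:test} gives a test for $\PSD(M)$ with $M\rho=O(\eps^{-b})$, where
\[
b=\max\{0,\ \beta-1-2\alpha+\kappa\}<\frac{2m_0\kappa}{m_0+1}.
\]
The quantity \eqref{eq:tvpc} is then $O(\eps^{2m_0\kappa-(m_0+1)b})$, which tends to zero. Composing the map with the test distinguishes $\mathcal G(N,\theta)$ from $\mathcal G(N,k,\theta)$ in time polynomial in $N$, with Type-I+II error probability at most $\frac23+o(1)$. This contradicts Hypothesis~\ref{hyp:pc}.
\end{proof}

\end{document}
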